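\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Tr}{Tr}
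\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\avg}{avg}

\title[Torsion of elliptic curves of large height]
{Frobenius Correspondences and the Torsion of Elliptic Curves of Large Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The torsion subgroup of an elliptic curve over a number field of degree
$d$ is expected to have order at most $d^{1+o(1)}$.  We prove this bound
for every curve whose $j$-invariant has height at least $d^8$.  The proof
compares N\'eron--Tate pairings on a modular curve with intersection
numbers on its square.  The comparison takes place on an auxiliary curve
of small height, written in weight-one Eisenstein coordinates.  Reduction
modulo many primes bounds the intersection numbers, and these bounds
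contradict the vanishing of central values forced by Kato's theorem.
\end{abstract}

\maketitle

\section{Introduction}

We bound the torsion of an elliptic curve $E$ over a number field $K$ in
terms of $d=[K:\Q]$.  Merel proved that such a bound exists \cite{Merel}.
The explicit bounds of Oesterl\'e and Parent \cite{DKSS,Parent} are at
least exponential in $d$.  Hindry and Silverman asked whether the true
order of magnitude is $d\log\log d$; see \cite{HS} and
\cite[Conjecture~1.1]{CP}.  Curves with complex multiplication attain this
order \cite{Breuer}.  We obtain the conjectured exponent as soon as the
height of $E$ exceeds a fixed power of $d$.

Write $h(j_E)$ for the absolute logarithmic Weil height of the
$j$-invariant.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C_\eps$ with the following
property.  If $E$ is an elliptic curve over a number field $K$ of degree
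$d$ and $h(j_E)\ge d^8$, then
\[
 \#E(K)_{\tors}\le C_\eps\,d^{1+\eps}.
\]
\end{theorem}

This follows from a two-sided estimate for the height of a curve with
more torsion.

\begin{theorem}\label{thm:window}
Let $0<\eta<1/10$.  Suppose that $E(K)_{\tors}$ has order $T$ and
exponent $N$, that $d\le T^{1-2\eta}$, and that $T$ is sufficiently large
in terms of $\eta$.  Then
\[
 \frac{N\,T^{1-\eta}}{d}\le h(j_E)\le N\,d^{3}\,T^{8\eta}.
\]
\end{theorem}

Comparing the two sides gives $T\ll_\eps d^{4+\eps}$ for all elliptic
curves.  The upper bound then becomes $h(j_E)\ll_\eps d^{7+\eps}$.
We do not obtain the exponent $1+\eps$ for the curves inside this range
of heights, so the question of Hindry and Silverman is not settled here.
The constants are ineffective, because Lemma~\ref{lem:cusp-mass} uses
Siegel's theorem.

Let $X$ be the modular curve classifying the torsion structure, $J$ its
Jacobian, and $x=\{x_1,x_2,\ldots\}$ the Galois orbit defined by $E$.
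By Kato's theorem, the class of $x$ in $J(\Q)\otimes\C$ has components
only at newforms $f$ with $L(f,1)=0$.  Since $L(f,1)$ is approximated by a
sum of length slightly greater than $T$, we obtain a relation
\begin{equation}\label{eq:intro-relation}
 \sum_{n\le T^{1+\eps}}\frac{\langle x,T_nx\rangle}{n}\approx0
\end{equation}
among N\'eron--Tate pairings, with a smooth cutoff understood.  For
curves of large height we show that the first term is large and that no
dyadic block of the other terms is appreciably negative.

There are two steps.  First we pass a curve of small height through the
pairs $(x_i,x_{i'})$ and their translates by automorphisms of $X$.  The
Hodge index theorem on its components replaces
$\langle x,T_nx\rangle$ by a positive combination of geometric
intersection pairings on $X\times X$ (Theorem~\ref{thm:comparison}).
Then we reduce these components modulo a prime $p$.  The correspondence
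$T_p^tT_p-2p$ contains the diagonal with a negative coefficient in
characteristic zero, but it is equivalent to an effective correspondence
in characteristic $p$.  The resulting inequality
(Theorem~\ref{thm:Frobenius}) allows us to multiply a block of
\eqref{eq:intro-relation} by the operator with eigenvalues
$|a_p(f)|^2/p-1$.  An average over $p$ makes that operator small.  The
argument requires both $np/d$ and $T^2/(npd)$ to be large, which is
possible precisely when $T/d$ is large.

The analytic rank zero quotient behind \eqref{eq:intro-relation} is the
one used by Merel, following Mazur and Kamienny.  Borisov and Gunnells
showed that, for $X_1(N)$, its differentials are spanned by products of
weight-one Eisenstein series, modulo Eisenstein series \cite{BG}.
Pa\c{s}ol assembled these products into one modular symbol and recovered
it from the Beilinson--Kato distribution \cite{Pasol}.  He also gave
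equations for $X(p)$ in weight-one coordinates.  We use the same
coordinates, together with Khuri-Makdisi's generation theorem \cite{KM},
to construct the auxiliary curve.  No formal immersion criterion is used.

Hindry and Silverman proved the bound $O(d\log d)$ when $j_E$ is
integral \cite{HS}.  The lower bound in Theorem~\ref{thm:window} refines
their method of averaging local heights.  Derickx and Stoll obtain linear
bounds for torsion primes under conjectures on newforms \cite{DS}, and
Yap gives a new proof of Merel's theorem \cite{Yap}.  By Frey's argument
\cite{Frey} and Abramovich's gonality bound \cite{Abramovich}, the exponent
of $E(K)_{\tors}$ is $O(\sqrt d)$ outside a finite set of $j$-invariants
for each $d$.  That argument rests on Faltings's theorem and does not
bound the heights in the finite set.  Effective forms of Vojta's
conjecture in bounded degree have been announced recently, as reported in
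\cite{GCD}; we do not use them, and our concern is polynomial dependence
on $d$.

The closest earlier height estimate is Parent's bound $O(p^5\log p)$,
under Brumer's conjecture, for quadratic points of $X_0(p)$ that do not
come from $X_0^+(p)(\Q)$ \cite{ParentHeights}.  Our use of the Hodge index
theorem descends from Mumford's inequality \cite{Mumford}, and auxiliary
sections on the square of a curve are central to Vojta's proof of the
Mordell conjecture \cite{Vojta}.  The positivity of Frobenius
correspondences is the mechanism of the Drinfeld--Vl\u{a}du\c{t} bound
\cite{DV}.

Section~\ref{sec:correspondences} treats Hecke and Frobenius
correspondences.  Section~\ref{sec:local} proves the lower bound for the
height and three local lemmas.  Section~\ref{sec:auxiliary} constructs the
auxiliary curve and proves the comparison.  Section~\ref{sec:proof} proves
the two theorems above.

\section{Hecke and Frobenius correspondences}\label{sec:correspondences}

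\subsection{The modular curve}

Fix $M\mid N$, and put $G=\Z/M\Z\times\Z/N\Z$ and $T=MN$.  Throughout,
$T$ is large, $\eps>0$ is arbitrarily small, and implied constants depend
only on $\eps$ and $\eta$.

Let $X/\Q$ be the compactified moduli curve of pairs $(E,\alpha)$, where
$\alpha:G\to E$ is an injective homomorphism.  It is smooth and proper
over $\Z[1/N]$.  It has $\varphi(M)$ conjugate geometric components
$X_\sigma$, defined over $\Q(\zeta_M)$.  Each is a quotient of $X(N)$.
Their degree $V$ over the $j$-line and their genus $g$ satisfy
\begin{equation}\label{eq:volume}
 V\asymp g\asymp TN,\qquad g\le V/12+1.
\end{equation}

Let $J/\Q$ be the Jacobian of $X$, so that $J_{\Qb}=\prod_\sigma J_\sigma$.
For $y\in X_\sigma(\Qb)$, let $\iota y\in J(\Qb)\otimes\R$ be the class of
$y$ minus a cusp of $X_\sigma$.  By the Manin--Drinfeld theorem this does
not depend on the cusp.  Hence $\iota$ commutes with Galois action and
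with modular correspondences.  The pairing $\langle\ ,\ \rangle$ is the
positive definite N\'eron--Tate pairing defined by the Poincar\'e bundle.

\subsection{Intersection numbers}

Let $C$ be a divisor on $X_\sigma\times X_{\sigma'}$, over $\Qb$ or over
$\overline{\mathbf F}_p$ with $p\nmid N$.  Write $e_1(C),e_2(C)$ for its
degrees over the two factors, $e(C)$ for their sum, and
$\gamma_C:J_{\sigma'}\to J_\sigma$ for the induced homomorphism.  On
$\Hom(J_{\sigma'},J_\sigma)\otimes\R$ put
\[
 (s,t)=\Tr(s^\dagger t),\qquad \|t\|^2=(t,t),
\]
where $\dagger$ is the Rosati adjoint and the trace is taken on $H_1$.
Then
\begin{equation}\label{eq:intersection}
 C\cdot C'=e_1(C)e_2(C')+e_2(C)e_1(C')-(\gamma_C,\gamma_{C'}).
\end{equation}
For an irreducible curve $C$, define
\[
 \tau_C(t)=\frac{(t,\gamma_C)}{g\,e(C)}.
\]
For the diagonal $\Delta$ we have $\tau_\Delta(1)=1$.

\begin{lemma}\label{lem:intersection}
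Let $D=\sum c_CC$ be an effective real divisor, written as a sum over
distinct irreducible curves.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item We have $\|\gamma_D\|^2\le e(D)^2+2g\sum c_C^2e(C)$.
 \item If $e_1(D)=e_2(D)=m$, then $\tau_C(\gamma_D)\le m/g+2c_C$ for every
 irreducible $C$.
 \item If $C$ runs over distinct irreducible curves with $\sum e(C)\le2V$,
 then for every $t$
 \[
  \sum_C\frac{(t,\gamma_C)^2}{Ve(C)}\ll\|t\|^2.
 \]
\end{enumerate}
\end{lemma}

\begin{proof}
Adjunction gives $C^2\ge-2-(2g-2)e(C)\ge-2g\,e(C)$, and distinct curves
meet nonnegatively.  Now (i) and (ii) follow from
\eqref{eq:intersection}.  In the situation of (iii), part (i) and
Cauchy--Schwarz give $\|\sum c_C\gamma_C\|^2\ll\sum c_C^2Ve(C)$ for
$c_C\ge0$.  Separating signs extends this to all real $c_C$.  Assertion
(iii) is the dual inequality.
\end{proof}

\subsection{The Hecke algebra}

For $(n,N)=1$ and $a\in(\Z/N\Z)^\times/\{\pm1\}$, define
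\[
 Z_{n,a}(E,\alpha)=\sum_{W\subset E\text{ cyclic of order }n}(E/W,a\alpha).
\]
We call $n$ the \emph{index} of $Z_{n,a}$, and write $\deg Z_{n,a}$ for the
number of terms.  These correspondences form a basis of a commutative
real algebra $\cH$.  It contains
\[
 \langle a\rangle=Z_{1,a},\qquad T_n=\sum_{m^2\mid n}Z_{n/m^2,m},
\]
and the transpose of $T_n$ is $T_n^t=\langle n\rangle^{-1}T_n$.  An element
$w=\sum c_ZZ$ is \emph{positive} if all $c_Z\ge0$.  Put
\begin{gather*}
 m(w)=\sum|c_Z|\deg Z,\qquad |w|_2^2=\sum c_Z^2\deg Z,\qquad
 |w|_\infty=\max|c_Z|,\\
 \cN(w)=m(w)/T+|w|_2 .
\end{gather*}

We identify $Z$ with its graph $\{(y,z):y\in Zz\}$.  Write
$w_{\sigma\sigma'}$ for the part of $w$ on $X_\sigma\times X_{\sigma'}$,
and also for the homomorphism it induces.  For a curve $C$ on that
surface, put $\tau_C(w)=\tau_C(w_{\sigma\sigma'})$.  Each $Z$ carries a
component to a single component.  Since $g\varphi(M)\ll T^2$,
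Lemma~\ref{lem:intersection}(i) gives, for every $\sigma'$,
\begin{equation}\label{eq:Hecke-norm}
 \sum_\sigma\|w_{\sigma\sigma'}\|\ll m(w)+\sqrt{g\varphi(M)}\,|w|_2\ll T\cN(w).
\end{equation}

For a prime $p\nmid N$, put
\begin{equation}\label{eq:Sp}
 S_p=\frac{T_p^tT_p}{p}-1=\frac{\langle p\rangle^{-1}T_{p^2}}p
     =\frac{1+Z_{p^2,p^{-1}}}{p}.
\end{equation}
This element is positive and symmetric, and it preserves each component.

\begin{theorem}[Frobenius inequality]\label{thm:Frobenius}
Let $w\in\cH$ be positive, and suppose that the prime $p\nmid N$ divides
none of its indices.  Every irreducible curve
$C\subset X_\sigma\times X_{\sigma'}$ over $\Qb$ satisfies
\[
 \tau_C\bigl(w(S_p-1)\bigr)
 \le\frac{2p\,m(w_{\sigma\sigma'})}{g}+\frac{4|w|_\infty}{p}.
\]
\end{theorem}

\begin{proof}
Reduce modulo a prime above $p$.  The curve $C$ specializes to an
effective divisor with the same degrees and intersection numbers.  Thus
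$\tau_C$ is a convex combination of the functionals of its components,
and it suffices to treat irreducible curves over $\overline{\mathbf F}_p$.

Let $\Fr$ send $(E,\alpha)$ to $(E^{(p)},\alpha^{(p)})$.  The
Eichler--Shimura relation is $T_p=\Fr+\langle p\rangle\Fr^t$, and
$\Fr\,\Fr^t=\Fr^t\Fr=p$ on $J$.  Put $\Omega=\langle p\rangle^{-1}\Fr^2$,
which maps each component to itself.  On $J$ we obtain
\[
 p(S_p-1)=T_p^tT_p-2p=\Omega+\Omega^t .
\]
Hence $w_{\sigma\sigma'}(S_p-1)=\gamma_D$ for the effective divisor
\[
 D=\frac1p\bigl((1\times\Omega)^*w_{\sigma\sigma'}
                +(\Omega\times1)^*w_{\sigma\sigma'}\bigr).
\]
Both degrees of $D$ equal $(p+p^{-1})m(w_{\sigma\sigma'})$.

At a geometric generic point $z$ the elliptic curve has endomorphism ring
$\Z$.  The divisors $Z(\Omega z)$, for $Z$ of index prime to $p$, are
therefore reduced and pairwise disjoint.  So the divisors
$(1\times\Omega)^*Z$ are reduced and have no common component.  The same
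holds for the divisors $(\Omega\times1)^*Z$.  Every coefficient of $D$ is
thus at most $2|w|_\infty/p$.  Apply Lemma~\ref{lem:intersection}(ii).
\end{proof}

\subsection{Isogenies within a finite set}

Conjugates of $E$ may be isogenous to one another.  We need to know that
this does not happen too often.

The algebra $\cH$ acts on the $\ell^2$-space of noncuspidal points
without complex multiplication, and transposition is the adjoint.  For a
single such point $y$ we have $\|wy\|_{\ell^2}=|w|_2$.  The operator
$T_p^tT_p$ is a direct sum of copies of the squared adjacency operator of
the $(p+1)$-regular tree, acting on the vertices of one parity.  Its norm
is at most $4p$.  Hence $\cH$ acts by bounded normal operators, and $S_p$
has norm at most $3$.

For a set $x$ of $d\le T$ such points, identified with its characteristic
function, put
\[
 \delta(w)=\frac{(x,wx)_{\ell^2}}{d},\qquad
 \beta(w)=\frac{\|wx\|_{\ell^2}}{\sqrt d}.
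\]
For positive $w$, both $\delta(w)$ and $|w|_2$ are at most $\beta(w)$.

\begin{lemma}\label{lem:moments}
Let $u=\sum_{n\le T^5}b_n\langle a_n\rangle T_n/\sqrt n$ with $b_n\ge0$,
and put $|b|^2=\sum b_n^2$.  Then
\[
 \beta(u)\ll T^\eps|b|,\qquad |u^tu|_2\ll T^\eps|b|^2 .
\]
\end{lemma}

\begin{proof}
Forgetting the level structure can only increase the $\ell^2$-norm of an
effective divisor.  The isogeny class of a curve without complex
multiplication is a restricted product of trees.  Under the spectral
measure of a vertex, the operators $T_n/\sqrt n$ become real random
variables $\lambda(n)$.  They are multiplicative and independent at
distinct primes.  For $a\ge1$ we have $|\lambda(p^a)|\le a+1$, and the
mean of $\lambda(p^a)$ lies in $[0,1/p]$.

Let $q\ge2$.  A constant $c$ and a variable $\zeta$ of mean zero satisfy
$\|c+\zeta\|_q^2\le c^2+(q-1)\|\zeta\|_q^2$, by the $2$-smoothness of
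$L^q$.  Also $(c+c')^2\le(1+p^{-2})c^2+(1+p^2)c'^2$.  Hence
\[
 \Bigl\|\sum_{a\ge0}c_a\lambda(p^a)\Bigr\|_q^2
 \le(1+p^{-2})c_0^2+C_q\sum_{a\ge1}(a+1)^4c_a^2 .
\]
As in Bonami's inequality, Minkowski's inequality allows us to apply this
one prime at a time.  The divisor bound then gives
$\|\sum b_n\lambda(n)\|_q\ll_qT^\eps|b|$.

The case $q=4$ is the second assertion.  The case $q=2k$ gives
$|u^k|_2\ll_k(T^\eps|b|)^k$.  Since $u$ is normal, Jensen's inequality gives
$\beta(u)^k\le\beta(u^k)\le\sqrt d\,|u^k|_2$.  Take $k\ge1/\eps$.
\end{proof}

\subsection{Central values}

The curve $X$ is isomorphic to $X'\times\operatorname{Spec}\Q(\zeta_M)$,
where $X'$ is the quotient of $X_1(T)$ by the diamond operators congruent
to $1$ modulo $N$.  The map to $X'$ divides $E$ by the marked point of
order $M$, and pulls back the marked point of order $N$ by the dual
isogeny.  Thus $J$ is isogenous over $\Q$ to a product of modular abelian
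varieties $A_f$.  Each $f$ is the twist, by a character modulo $M$, of a
weight-two form of level $T$ whose character is defined modulo $N$.  The
level of $f$ therefore divides $T$ \cite[Proposition~3.64]{Shimura}.

By Eichler--Shimura theory, the eigensystems of $\cH$ on $J$ are the
systems $T_n\mapsto a_n(f)$ of these newforms.  Write $w(f)$ for the
eigenvalue of $w$.  Then $w^t(f)=\overline{w(f)}$ and $|S_p(f)|\le3$.
Distinct eigenspaces of the Tate module have no common Galois
constituent.  Consequently $\End_\Q(J)$ commutes with $\cH$.

Kato proved that $A_f(\Q)$ is finite if $L(f,1)\ne0$
\cite[Corollary~14.3]{Kato}.  Fix a smooth nonincreasing function $W$ equal
to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.  For $Y\ge1$, put
\[
 L_Y=\sum_{(n,N)=1}W(n/Y)\frac{T_n}{n}\in\cH .
\]

\begin{proposition}\label{prop:Kato}
If $f$ occurs in $J(\Q)\otimes\C$, then $L_Y(f)\ll T^\eps(T/Y)^{1/2}$.
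\end{proposition}

\begin{proof}
Let $\widetilde W$ be the Mellin transform of $W$, and let $L^{(N)}$ be the
$L$-function without its factors at primes dividing $N$.  Then
\[
 L_Y(f)=\frac1{2\pi i}\int_{\re s=1}L^{(N)}(f,1+s)\widetilde W(s)Y^s\,ds .
\]
Move the contour to $\re s=-1/2$.  The residue at zero vanishes by Kato's
theorem.  On the new line the convexity bound gives
$L(f,1+s)\ll T^{1/2+\eps}(1+|s|)^2$.  Each removed Euler polynomial has
absolute value at most $4$ there.
\end{proof}

\section{Local heights and Eisenstein coordinates}\label{sec:local}

For a place $v$ of a number field $k$, put $n_v=[k_v:\Q_v]/[k:\Q]$.  The
absolute value $|\cdot|_v$ extends the usual one on $\Q_v$.

\subsection{A lower bound for the height}

\begin{proposition}\label{prop:lower}
Suppose $G\subset E(K)$ and $d=[K:\Q]\le T^{1-2\eta}$.  Then $j_E$ is not
integral, and $h(j_E)\gg NT^{1-\eps}/d$.
\end{proposition}

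\begin{proof}
Let $\lambda_v$ be the N\'eron functions, normalized as in
\cite[Chapter~VI]{Silverman}.  At each place define $\ell_v\ge0$ and a
homomorphism $r_v:G\to\R/\Z$ as follows.

If $v$ is finite and $|j_E|_v\le1$, put $\ell_v=0$ and $r_v=0$; here
$\lambda_v\ge0$.  If $v$ is finite and $|j_E|_v>1$, use the Tate
parametrization over an extension of degree at most two.  Put
$\ell_v=\log|j_E|_v$ and $r_v(u)=\log|u|_v/\log|q|_v$.  Then
\begin{equation}\label{eq:Tate}
 \lambda_v\ge\ell_v\sum_{k\ne0}\frac{e^{2\pi ikr_v}}{4\pi^2k^2},
 \qquad n_v\ell_v\ge\frac{\log2}{2d}\ord(r_v).
\end{equation}
If $v$ is infinite, write $E=\C/(\Z+\Z\tau)$ with $\tau$ reduced.  Put
$\ell_v=2\pi\im\tau$ and $r_v(z)=\im z/\im\tau$.

We claim that, for every $r\in\Hom(G,\R/\Z)$,
\begin{equation}\label{eq:local-average}
 \sum_{P\in G\setminus0}\bigl(1+\cos2\pi r(P)\bigr)\lambda_v(P)
 \ge cT\ell_v\mathbf 1_{r=r_v}-O\bigl(\ell_v+\mathbf 1_{v\mid\infty}\log T\bigr),
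\end{equation}
with an absolute $c>0$.  The weight is nonnegative and has nonnegative
Fourier coefficients.  At a finite place, insert \eqref{eq:Tate}, add the
term $P=0$, and keep only $k=\pm1$.

At an infinite place we use Elkies's smoothing.  The function
$\lambda_v$ has nonnegative Fourier coefficients, equal to
$\ell_v/4\pi^2$ at $\pm r_v$.  Let $\lambda'$ be its convolution with a
Gaussian of variance $1/T$ in $z$.  The coefficients remain nonnegative,
and those at $\pm r_v$ remain $\gg\ell_v$.  The Laplacian of $\lambda_v$ is
at most $2\pi/\im\tau$, so $\lambda_v\ge\lambda'-O(1/T)$.  Finally
$\lambda'(0)\ll\ell_v+\log T$.  The same argument therefore proves
\eqref{eq:local-average}.

Put $\ell=\sum n_v\ell_v=h(j_E)+O(1)$.  Torsion points have height zero, so
summing \eqref{eq:local-average} gives
\begin{equation}\label{eq:mass}
 \sum_{v:\,r_v=r}n_v\ell_v\ll\frac{\ell+\log T}{T}.
\end{equation}
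An infinite place has $n_v\ell_v\ge1/d$.  Hence $\ell\gg T/d$, and the
right side of \eqref{eq:mass} is $O(\ell/T)$.

At most $d$ characters come from infinite places.  For $e\mid N$, at most
$T/e$ characters are killed by $N/e$.  So only $o(T)$ characters have
order below $NT^{-\eps}$.  By \eqref{eq:mass}, these two sets account for
$o(\ell)$ in the sum defining $\ell$.  There is consequently a finite
place with $\ell_v>0$ and $\ord(r_v)\ge NT^{-\eps}$.  For this place,
\eqref{eq:Tate} and \eqref{eq:mass} give $NT^{-\eps}/d\ll\ell/T$.
\end{proof}

\subsection{Eisenstein coordinates}

Let $\cL=j^*\mathcal O(1)$.  We regard its sections as modular functions
and metrize it by $\|f\|_v=|f|_ve^{-\psi_v}$, where
\[
 \psi_v=\log\max(1,|j|_v)\quad(v\nmid\infty),\qquad
 \psi_v=\tfrac12\log(1+|j|_v^2)\quad(v\mid\infty).
\]
This adelic line bundle is nef, and $0\le h_\cL-h(j)\le\frac12\log2$.  By
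\eqref{eq:volume}, the dimension $r$ of $H^0(X_\sigma,\cL)$ satisfies
$V/2\le r\le V$.

\begin{lemma}\label{lem:basis}
The space $H^0(X_\sigma,\cL)$ has a basis $f_1,\ldots,f_r$ over
$\Q(\zeta_N)$ with $\|f_i\|_v\le1$ at finite places and
$\|f_i\|_v\le T^{O(1)}$ at infinite places.
\end{lemma}

\begin{proof}
The sections are the modular forms of weight $12$ divided by the
discriminant form.  Let $s_a$, for $a\in(\Z/N\Z)^2$, be the weight-one
Eisenstein series on $\Gamma(N)$, normalized as in \cite[\S7]{Pasol}.  The
algebra they generate contains all modular forms on $\Gamma(N)$ of weight
at least two \cite[Theorems~3.5 and 5.1]{KM}.  Choose the basis among the
traces to $X_\sigma$ of monomials of degree $12$ in the $2Ns_a$, divided by
the discriminant.

The $2Ns_a$ have expansions in $\Z[\zeta_N][[q^{1/N}]]$ and are bounded by
$N^{O(1)}$ on the standard fundamental domain.  Both $\mathrm{SL}_2(\Z)$
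and Galois conjugation permute them.  This proves the rationality and the
archimedean bound.  It also shows that the $i$th coefficient of the
characteristic polynomial of a basis element over $\C(j)$ lies in
$\Z[\zeta_N][j]$ and has degree at most $i$.  This gives the bound at
finite places.
\end{proof}

\subsection{Coordinate discs}

Let $y\in X(k)$ have $j$-invariant $j_0\ne0,1728,\infty$.  Put
\[
 \rho_v(y)=\min(|j_0|_v,|j_0-1728|_v)\cdot
 \begin{cases}|6N|_v^{10},&v\nmid\infty,\\ T^{-10},&v\mid\infty.\end{cases}
\]
The product formula gives
\begin{equation}\label{eq:radii}
 -\sum_vn_v\log\rho_v(y)=h_\cL(y)+O(\log T).
\end{equation}

\begin{lemma}\label{lem:discs}
At every place, $y$ has an analytic neighbourhood $D_v(y)$ that $j$ maps
isomorphically onto the disc $|j-j_0|_v<\rho_v(y)$.  At an infinite place
the same holds for the radius $T^{10}\rho_v(y)$.
\end{lemma}

\begin{proof}
At an infinite place the larger disc contains no branch point.  Let $v$
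be finite, and enlarge $k_v$ as needed.  If $|j_0|_v>1$, then the Tate
parameter satisfies $|q/q_0-1|_v<|6N|_v^{10}$ on the disc.  Thus
$q^{1/N}$ is analytic there, and the level structure extends.

If $|j_0|_v\le1$, consider the family
\[
 Y^2=X^3-3j(j-1728)X-2j(j-1728)^2 .
\]
Write $j=j_0+ct$, with $|c|_v=|6|_v^7\min(|j_0|_v,|j_0-1728|_v)$.  The two
coefficients differ from their values at $j_0$ by factors in
$1+6^7tO_v[t]$.  The change of variables giving a smooth Weierstrass model
at $t=0$ therefore gives an elliptic curve over $O_v[[t]]$.

By smoothness, an $N$-torsion point at $t=0$ extends to a section $P$.
The formal parameter of $NP$ lies in $tO_v[[t]]$.  On $|t|_v<|N|_v^3$ we
can divide $NP$ by $N$ in the formal group.  Indeed, multiplication by
$N$ is invertible if $v\nmid N$, and the logarithm and exponential converge
if $v\mid N$.  Subtracting the quotient from $P$ gives an analytic
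$N$-torsion section.  So the level structure again extends.
\end{proof}

\subsection{Mass near the cusps}

\begin{lemma}\label{lem:cusp-mass}
If $\omega\in H^0(X(\C),\Omega^1)$ is an eigenvector of $\cH$, then
\[
 \int_{X(\C)}\psi_\infty\,i\omega\wedge\bar\omega
 \ll T^\eps\int_{X(\C)}i\omega\wedge\bar\omega .
\]
\end{lemma}

\begin{proof}
Let $f$ be the associated newform.  For each level structure $\alpha$ on
the Tate curve, write $\omega=\sum_{n\ge1}c_\alpha(n)q^{n/N}\,dq/q$.  Put
$b(n)=\sum_\alpha|c_\alpha(n)|^2/n$.  Suppose $n_0\mid N^\infty$ and
$(n_1,N)=1$.  The $n_0$th coefficient of $T_{n_1}\omega$ at $\alpha$ is
$c_{\alpha'}(n_0n_1)$, where $\alpha\mapsto\alpha'$ is a permutation.  Hence
$b(n_0n_1)=b(n_0)|a_{n_1}(f)|^2/n_1$.

Let $E(\tau,s)$ be the real analytic Eisenstein series of level one.
Unfolding gives, with a constant $c$ independent of $s$,
\[
 \int E(\tau,s)\,i\omega\wedge\bar\omega
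 =c\,\Gamma(s+1)\Bigl(\frac N{4\pi}\Bigr)^{s}R(s)
   \sum_{n_0\mid N^\infty}\frac{b(n_0)}{n_0^s},
 \qquad R(s)=\sum_{(n,N)=1}\frac{|a_n(f)|^2}{n^{1+s}} .
\]
We have $\psi_\infty\ll E(\tau,1+\eps)$, and the residue of $E$ at $s=1$ is
constant.  The sum over $n_0$ decreases in $s$.  The ratio to be bounded is
therefore
\[
 \ll N^\eps R(1+\eps)/\operatorname{Res}_{s=1}R(s).
\]
Here $R(1+\eps)\ll1$ by the Ramanujan bound.  The residue is
$\gg T^{-\eps}$ by the estimate $L(1,\operatorname{Ad}f)\gg T^{-\eps}$ of
Hoffstein and Lockhart \cite{HL}.
\end{proof}

\section{Heights on an auxiliary curve}\label{sec:auxiliary}

In this section $S=X_\sigma\times X_{\sigma'}$ and $\cA=\cL\boxtimes\cL$.
For a section $F$ of $\cA$, put
\[
 h(F)=\sum_vn_v\log\sup\|F\|_v .
\]
Let $B\subset S(\Qb)$ be a set of $n$ points.  We assume that each of its
projections has at most $V$ elements.  We also assume that all
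coordinates have $j\ne0,1728,\infty$ and the same height
$h_\cL=H\ge\log T$.

\subsection{Construction of the curve}

\begin{proposition}\label{prop:Siegel}
Suppose that $B$ is stable under $\operatorname{Gal}(\Qb/\Q(\zeta_N))$ and
$n\le V^2/16$.  There is a nonzero section $F$ of $\cA$ vanishing on $B$,
with $h(F)\ll H$, such that $h(F)$ and the multiplicities of the
components of $\dv F$ are all
\begin{equation}\label{eq:kappa}
 \ll\log T+\frac nV+\sqrt{\frac{nH}V}+\frac{nH}{V^2}.
\end{equation}
\end{proposition}

\begin{proof}
Use the $r^2$ products of the bases in Lemma~\ref{lem:basis}.  Put
\[
 k=\min\Bigl(\lfloor V/2\rfloor,\ \bigl\lceil2n/r+\sqrt{nH/V}\,\bigr\rceil\Bigr),
\]
so that $2n\le rk\le r^2$.  Each equation $F(b)=0$ has height at most
$2H+O(\log T)$.  In the span of any $rk$ basis vectors, the solutions thus
form a subspace over $\Q(\zeta_N)$ of dimension at least $rk/2$ and height
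$O(nH)$.  The root discriminant of $\Q(\zeta_N)$ is at most $N$.  Siegel's
lemma, in the form given by the adelic theorem of Minkowski \cite{BV},
provides a nonzero solution with integral coordinates whose conjugates
are at most
\[
 \exp O\bigl(nH/(rk)+\log T\bigr).
\]
Call the solutions satisfying this bound \emph{small}.  Their span meets
every coordinate subspace of dimension $rk$.  Its codimension is
therefore less than $rk$.

On the other hand, the sections vanishing to order at least $k$ along an
irreducible curve $C$ have codimension at least $rk$.  For a fibre this is
Riemann--Roch, since $V-k>2g-2$.  Otherwise take a subspace
$U\subset H^0(X_{\sigma'},\cL)$ of dimension $k$, and suppose that
$F\in H^0(X_\sigma,\cL)\otimes U$ vanishes to order $k$ along $C$.  For
general $(y,z)\in C$, the element $F(y,\cdot)$ of $U$ vanishes to order $k$
at $z$.  The Wronskian of $U$ is nonzero at $z$, so $F(y,\cdot)=0$.  Hence
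$F=0$, as required.

Fix a small solution $F_1\ne0$.  Its divisor has at most $2V$ components.
By the two codimension estimates, some combination $F_2$ of at most $r^2$
small solutions, with integer coefficients in $[0,2V]$, has order less
than $k$ along all of them.  If $F_2/F_1$ is constant, take $F=F_1$.

Otherwise the fixed part of the pencil $F_1+cF_2$ has multiplicities less
than $k$.  Its moving part is reduced for all but $O(V)$ values of $c$, by
the Riemann--Hurwitz formula for $F_1/F_2$ on one general fibre of each
projection.  Choose such an integer $c=O(V)$ and put $F=F_1+cF_2$.  In both
cases the multiplicities are at most $k$, and $h(F)\ll nH/(rk)+\log T$.
\end{proof}

\subsection{The Poincar\'e bundle}

We use intersection numbers of integrable adelic line bundles
\cite{Zhang,CLT}, divided by the degree of the ground field $k$.  On a
curve, the form is negative semidefinite on bundles of degree zero.  This
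is the Hodge index theorem of Faltings and Hriljac
\cite{Faltings,Hriljac}; see \cite{YZ} for adelic metrics.  We take $k$
large enough to define the cusps, all homomorphisms between the
Jacobians, and all points and curves under consideration.

We may assume that the minimal regular models $\cX,\cX'$ of the two
factors are strictly semistable.  Their product has a regular resolution
$\cS$ with no exceptional divisors \cite[\S6]{GS}.  For
$t\in\Hom(J_{\sigma'},J_\sigma)$, pull back the Poincar\'e bundle on the
N\'eron models, with its canonical hermitian metric, by $(\iota,t\iota)$.
This gives a hermitian $\Q$-line bundle on the smooth locus of
$\cX\times\cX'$ \cite{MB}.  It extends uniquely to $\cS$.  Denote it by
$\cP_t$, and extend the definition linearly to real $t$.

On the fibre over a $k$-point of either factor, $\cP_t$ is the flat
extension of a bundle of degree zero.  Thus
\[
 h_{\cP_t}(y,z)=\langle\iota y,t\iota z\rangle
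 \quad\text{for }(y,z)\in S(k),
\]
and $\cP_t$ is numerically trivial on the fibres over the cusps.
Geometrically, $\cP_t\cdot C=(t,\gamma_C)$ and $\cP_t^2=-\|t\|^2$.

\begin{lemma}\label{lem:Poincare}
\begin{enumerate}[label=\textup{(\roman*)}]
 \item At every place, $c_1(\cP_t)^2$ is a nonpositive measure of mass
 $-\|t\|^2$.
 \item Let $v$ be finite and $C\subset S$ a curve.  Then $c_1(\cP_t|_C)$
 vanishes over every open disc of either factor that contains a $k$-point.
 \item There is $t'$ with $\|t'\|\ll T^\eps\|t\|$ such that the arithmetic
 intersection numbers satisfy
 \[
  \cP_t^2\cdot\cA=-(t',t),\qquad (\cP_t\cdot\cA)|_C=(t',\gamma_C)
 \]
 for every irreducible curve $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a finite place, $\cP_t$ has degree zero on every curve lying over a
smooth closed point of $\cX$ or $\cX'$.  Each vertical component of $\cS$
is birational to a product of two curves, and $\cP_t$ has degree zero on
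a general fibre.  The Hodge index theorem on these surfaces gives (i).  A
disc as in (ii) misses the minimal skeleton, so it reduces to a single
smooth point.  This gives (ii).

At an infinite place, let $(\omega_a)$ be an orthonormal basis of
differentials on $X_\sigma$.  Then
\begin{equation}\label{eq:curvature}
 c_1(\cP_t)=i\sum_a\bigl(\omega_a(y)\wedge\overline{t^*\omega_a}(z)
                      +t^*\omega_a(z)\wedge\overline{\omega_a}(y)\bigr).
\end{equation}
The square of this form is nonpositive, which completes (i).

For $s\in\End(J_\sigma)\otimes\R$, define
\[
 \Lambda(s)=\sum_{v\mid\infty}n_v\,2\re\sum_a
  \int_{X_{\sigma,v}}\psi_v\,i\omega_a\wedge\overline{s^*\omega_a}.
\]
Intersect with $\operatorname{pr}_1^*\cL$ using its section $1$.  The
divisor of this section consists of cuspidal fibres and contributes zero.
At a finite place, $\{\psi_v>0\}$ is a union of open discs about the
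cusps.  Neither $c_1(\cP_t|_C)$ nor $c_1(\cP_t)^2$ has mass over it.  Thus
\eqref{eq:curvature} gives
\[
 \cP_t^2\cdot\operatorname{pr}_1^*\cL=-\Lambda(tt^\dagger),\qquad
 (\cP_t\cdot\operatorname{pr}_1^*\cL)|_C=\Lambda(t\gamma_C^\dagger).
\]
Write $\Lambda(s)=\Tr(\vartheta s)$, with
$\vartheta=\vartheta^\dagger\in\End(J_\sigma)\otimes\R$.

Suppose $s$ is symmetric and positive semidefinite.  Extend it by zero to
$J$, and let $\bar s$ be the average of its Galois conjugates.  Then
$\Lambda(s)$ is given by the same integral over $X(\C)$, with $\bar s$ in
place of $s$.  The element $\bar s$ is positive semidefinite and commutes
with $\cH$.  It therefore has an orthonormal eigenbasis consisting of
eigenvectors of $\cH$.  Lemma~\ref{lem:cusp-mass} gives
$0\le\Lambda(s)\ll T^\eps\Tr s$.  Applying this to the spectral
projectors of $\vartheta$ shows that its eigenvalues are $O(T^\eps)$.

The second factor gives an element $\vartheta'$ in the same way.  Take
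$t'=\vartheta t+t\vartheta'$.
\end{proof}

\subsection{Green functions}

Let $F$ be a nonzero section of $\cA$ vanishing on $B$.  List the
normalizations of the components of $\dv F$, repeated according to
multiplicity, as $C_1,C_2,\ldots$.  Let $m_b$ be the multiplicity of
$\dv F$ at $b\in B$.

For $b=(y,z)$, let $u,u'$ be the coordinates on $D_v(y)\times D_v(z)$
obtained by centring $j$ and scaling the radii to one.  Put
\[
 g_{b,v}=-\log\max(|u|_v,|u'|_v)
\]
on this bidisc, and $g_{b,v}=0$ outside it.  On $C_a$ these are Green
functions for the scheme-theoretic inverse image $Z_{a,b}$ of $b$.  We
have $\sum_a\deg Z_{a,b}=m_b$.  Define the arithmetic divisor
\[
 \cB_a=\Bigl(\sum_b\frac{Z_{a,b}}{m_b},\ \max_b\frac{g_b}{m_b}\Bigr)
 \quad\text{on }C_a.
\]
All these metrics are integrable.  At finite places they come from models,
and at infinite places they are locally differences of plurisubharmonic
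weights.

\begin{lemma}\label{lem:self-intersection}
If $h(F)\ll H$, then $\sum_a\cB_a^2\ge-O(nH)$.
\end{lemma}

\begin{proof}
We first reduce to one point.  Let $(Z_1,g_1)$ and $(Z_2,g_2)$ be
arithmetic divisors on a curve, with $Z_1,Z_2$ effective and disjoint.  Put
$U=(0,\min(g_1,g_2))$ and $G_i=(Z_i,g_i)-U$.  The Green function of $G_1$
vanishes on the open set where that of $G_2$ is positive.  Hence
$G_1\cdot G_2=0$, and
\[
 \bigl(Z_1+Z_2,\max(g_1,g_2)\bigr)^2-(Z_1,g_1)^2-(Z_2,g_2)^2=-U^2\ge0 .
\]
By induction, $\cB_a^2\ge\sum_bm_b^{-2}(Z_{a,b},g_b)^2$.

Now blow up $S$ at $b=(y,z)$, and let $\cE$ be the exceptional divisor
with Green functions $g_{b,v}$.  We have $c_1(\cE)^2=-\pi_v$, where $\pi_v$
is a probability measure on the distinguished boundary of the bidisc.  At
an infinite place this follows from the local expression
\[
 g_b=\log\max(1,|u|,|u'|)-\log\max(|u|,|u'|).
\]
At a finite place, choose a model in which the bidisc is the residue
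class of a smooth point, and blow up the section $b$.

Using the section $1$ of $\cA$, we find
\[
 \cE^2\cdot\cA=-\sum_vn_v\int(\psi_v\circ\operatorname{pr}_1
        +\psi_v\circ\operatorname{pr}_2)\,d\pi_v=-2H+O(1).
\]
The restriction of $-\cE$ to the exceptional line is $\mathcal O(1)$, with
the maximum metric weighted by the two radii.  Since $g_b$ vanishes on the
support of $\pi_v$, equation \eqref{eq:radii} gives
\[
 \cE^3=-\sum_vn_v\log\bigl(\rho_v(y)\rho_v(z)\bigr)=2H+O(\log T).
\]
Finally, $F$ is a section of $\cA-m_b\cE$ whose divisor is the strict
transform of $\dv F$.  Therefore
\[
 \sum_a(Z_{a,b},g_b)^2
 =\cE^2\cdot(\cA-m_b\cE)-\sum_vn_v\int\log\|F\|_v\,d\pi_v\ge-O(m_bH).
\]
Divide by $m_b^2$ and sum over $b$.
\end{proof}

\subsection{Comparison with intersection numbers}

Put $H_0=2gH/V$, so that $H_0\asymp H$.

\begin{theorem}[Comparison]\label{thm:comparison}
Let $F\ne0$ vanish on $B$, with $h(F)\ll H$.  Let $\kappa\ge1$ bound $h(F)$
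and the multiplicities of the components of $\dv F$.  There are numbers
$\nu_C\ge0$, indexed by these components, with
\[
 \sum_C\nu_C=n,\qquad \nu_C\le\#(B\cap C),
\]
such that every $t\in\Hom(J_{\sigma'},J_\sigma)\otimes\R$ satisfies
\[
 \sum_{(y,z)\in B}\langle\iota y,t\iota z\rangle
 =H_0\sum_C\nu_C\,\tau_C(t)+O\bigl(T^\eps\|t\|\sqrt{nH\kappa}\,\bigr).
\]
\end{theorem}

\begin{proof}
Assume $\|t\|=1$, and write $\cP=\cP_t$.  On $C_a$, the degrees of
$\cP$, $\cA$, and $\cB_a$ are respectively
\[
 p_a=(t,\gamma_{C_a}),\qquad w_a=Ve(C_a),\qquad
 \nu_a=\sum_b\frac{\deg Z_{a,b}}{m_b}.
\]
Let $\nu_C$ be the sum of the $\nu_a$ over the copies of $C$.  These
numbers have the two stated properties.  Since each projection of $B$ has
at most $V$ points, $\nu_a\le w_a$.  Since $\sum_ae(C_a)=2V$,
Lemma~\ref{lem:intersection}(iii) gives, for every $s$,
\begin{equation}\label{eq:Bessel}
 \sum_a(s,\gamma_{C_a})^2/w_a\ll\kappa\|s\|^2 .
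\end{equation}

\smallskip\noindent
\emph{The main term.}
The product of $\cB_a$ with $\cP$ or $\cA$ is a weighted sum of heights of
points of $B$, plus integrals of the Green function against the
curvature.  At finite places these integrals vanish, by
Lemma~\ref{lem:Poincare}(ii) and the constancy of $\psi_v$ on the discs.

At an infinite place, \eqref{eq:curvature} bounds $|c_1(\cP)|$ on $C_a$
by the pullbacks of $\sum i\omega_a\wedge\overline{\omega_a}$ and
$\sum it^*\omega_a\wedge\overline{t^*\omega_a}$.  These forms have mass
$O(V)$.  Their densities are subharmonic on discs $T^{10}$ times larger
than the $D_v$.  Their integrals against $-\log|u|$ on $D_v$ are thus
$O(VT^{-20})$, and the same bound holds for $c_1(\cL)$.  As $n\le V^2$ and
$V\ll T^2$, the sum of the absolute values of all the integrals is $O(1)$.
Also $|p_a|\ll w_a$.  Consequently
\begin{equation}\label{eq:main-term}
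 \sum_a\Bigl(\cP-\frac{p_a}{w_a}\cA\Bigr)\cdot\cB_a
 =\sum_{(y,z)\in B}\langle\iota y,t\iota z\rangle
  -H_0\sum_C\nu_C\tau_C(t)+O(1).
\end{equation}

\smallskip\noindent
\emph{The Hodge index theorem.}
On $C_a$ consider the classes of degree zero
\[
 D_a=\cP-\frac{p_a}{w_a}\cA,\qquad D_a'=\cB_a-\frac{\nu_a}{w_a}\cA .
\]
With all products taken on $C_a$, put
\[
 I_a=-\cP^2+2\frac{p_a}{w_a}\,\cP\cdot\cA,\qquad
 I_a'=-\cB_a^2+2\frac{\nu_a}{w_a}\,\cB_a\cdot\cA .
\]
Then $I_a=-D_a^2+(p_a/w_a)^2\cA^2$ and
$I'_a=-D_a'^2+(\nu_a/w_a)^2\cA^2$.  All four summands are nonnegative, by
the Hodge index theorem and the nefness of $\cA$.  Moreover,
\[
 D_a\cdot\cB_a=D_a\cdot D_a'-\frac{p_a\nu_a}{w_a^2}\cA^2
               +\frac{\nu_a}{w_a}\cP\cdot\cA .
\]
Cauchy--Schwarz and Lemma~\ref{lem:Poincare}(iii) therefore give
\begin{equation}\label{eq:Hodge}
 \sum_a|D_a\cdot\cB_a|
 \le\Bigl(\sum_aI_a\Bigr)^{1/2}\Bigl(\sum_aI_a'\Bigr)^{1/2}
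    +\sum_a\frac{\nu_a}{w_a}|(t',\gamma_{C_a})| .
\end{equation}

\smallskip\noindent
\emph{The three sums.}
By \eqref{eq:Bessel} and $\nu_a\le w_a$, the last sum is
$\ll T^\eps\sqrt{n\kappa}$.  Lemma~\ref{lem:self-intersection} and
$\nu_a\le w_a$ give $\sum I_a'\ll nH$.  By Lemma~\ref{lem:Poincare},
\[
 -\sum_a\cP^2|_{C_a}
 =-\cP^2\cdot\cA+\sum_vn_v\int\log\|F\|_v\,\bigl(-c_1(\cP)^2\bigr)
 \le O(T^\eps)+h(F).
\]
The sign of the measure is used here.  Finally \eqref{eq:Bessel}, applied
to $t$ and $t'$, gives
$\sum|p_a(t',\gamma_{C_a})|/w_a\ll T^\eps\kappa$.  Hence
$\sum I_a\ll T^\eps\kappa$.  Insert these bounds in \eqref{eq:Hodge} and
compare with \eqref{eq:main-term}.
\end{proof}

\section{The torsion bound}\label{sec:proof}

Let $E$ satisfy the hypotheses of Theorem~\ref{thm:window}.  An
isomorphism $G\simeq E(K)_{\tors}$ defines a point of $X$.  Let $x$ be its
Galois orbit.  Replacing $K$ by the residue field only strengthens the
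conclusion, so we may assume $\#x=d$.  Each component contains
$d_0=d/\varphi(M)$ points of $x$, all of the same height $H=h_\cL$.

Proposition~\ref{prop:lower} gives the lower bound in the theorem and
shows that $E$ has no complex multiplication.  We suppose from now on that
\begin{equation}\label{eq:hypothesis}
 d\le T^{1-2\eta},\qquad H\ge Nd^3T^{8\eta},
\end{equation}
and derive a contradiction.  Put
\[
 \xi=T^{-\eta},\qquad Q=T^{\eta/10}.
\]

\subsection{The spectral measure}

The class $\iota x=\sum_{y\in x}\iota y$ belongs to $J(\Q)\otimes\R$.
Define
\[
 \mu(w)=\frac{\langle\iota x,w\,\iota x\rangle}{dH_0}\qquad(w\in\cH).
\]
The algebra $\cH$ acts by normal operators for the N\'eron--Tate pairing.
Hence $\mu(w)=\sum_f\mu_fw(f)$ with $\mu_f\ge0$.  Proposition~\ref{prop:Kato}
applies to every $f$ with $\mu_f>0$.  We use the functionals
$\delta,\beta$ attached to the set $x$.

\begin{proposition}\label{prop:inequalities}
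Let $w\in\cH$ be positive.  Then
\begin{equation}\label{eq:A}
 \mu(w)\le2\delta(w)+O\bigl(\xi\cN(w)\bigr).
\end{equation}
If the prime $p\nmid N$ divides no index of $w$, then
\begin{equation}\label{eq:B}
 \mu(w)\ge\mu(wS_p)
  -O\Bigl(\xi\Bigl(\frac{p\,m(w)}T+|w|_2+\frac{T|w|_\infty}p\Bigr)\Bigr).
\end{equation}
For $w=1$ we have the stronger inequality
\begin{equation}\label{eq:B1}
 \mu(1)\ge1+\mu(S_p)-O\bigl(\xi(p/T+T/p)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
The automorphisms $\operatorname{diag}(a^{-1},a)$ of $G$, for
$a\in(\Z/N\Z)^\times/\{\pm1\}$, act on $X$ over $\Q$.  They preserve each
component, commute with $\cH$, and act freely on noncuspidal points
without complex multiplication.  The stabilizer of $x$ has order at most
$d_0$.  The distinct translates of $x$ are disjoint, and their number
$\rho$ satisfies
\[
 \varphi(N)/(2d_0)\le\rho\le N .
\]

Fix $\sigma,\sigma'$.  Let $B$ consist of the pairs of distinct points
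$(y,z)\in X_\sigma\times X_{\sigma'}$ belonging to a common translate of
$x$.  Then $n\le\rho d_0^2$.  Since $d_0\ll NT^{-\eta}$, the hypotheses of
Section~\ref{sec:auxiliary} hold.  If $B$ is nonempty, apply
Theorem~\ref{thm:comparison} to the section of
Proposition~\ref{prop:Siegel}.

When $\sigma=\sigma'$, apply the theorem also to the $\rho d_0$ pairs
$(y,y)$, with $F=j(y)-j(z)$.  This section has reduced divisor and
$h(F)\le0$.  The diagonal is its only component through these pairs.

Add the resulting formulas for $t=w_{\sigma\sigma'}$ and divide by
$\rho dH_0$.  All translates of $x$ make the same contribution, so the
left side is $\mu(w)$.  By \eqref{eq:Hecke-norm}, the error is
\[
 \ll T^\eps\cN(w)\Bigl(\frac{T^2\kappa}{\rho H}\Bigr)^{1/2}.
\]
We have $n/V\ll H$, so \eqref{eq:kappa}, \eqref{eq:volume}, and
\eqref{eq:hypothesis} give
\begin{align*}
 \frac{T^2\kappa}{\rho H}
 &\ll\frac{T^2\log T}{\rho H}+\frac{T^2d_0}{\sqrt{\rho HV}}
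     +\frac{T^2d_0^2}{V^2}\\
 &\ll T^\eps\Bigl(\frac{Nd^2}H+\sqrt{\frac{Nd^3}H}+\frac{d^2}{T^2}\Bigr)
  \ll T^{\eps-4\eta}.
\end{align*}
After dividing the weights by $\rho d$, we have shown that, for all
$w\in\cH$,
\begin{equation}\label{eq:cycle}
 \mu(w)=\tau_\Delta(w)+\sum_C\nu_C\tau_C(w)+O\bigl(\xi\cN(w)\bigr).
\end{equation}
Here $\tau_\Delta(w)$ has the same value on each component.  The weights
$\nu_C\ge0$ have sum at most $d_0^2/d$ on each surface
$X_\sigma\times X_{\sigma'}$, and hence at most $d$ in all.  If $C$ is the
part of a Hecke correspondence $Z$ on one of these surfaces, then $C$ is
irreducible.  In that case $d\nu_C$ is at most the number of pairs of
distinct points of $x$ lying on $C$.

Note that $d_0/g\ll\xi/T$ and $d\le\xi T$.  Inserting
Lemma~\ref{lem:intersection}(ii) in \eqref{eq:cycle} proves \eqref{eq:A}.
Next apply \eqref{eq:cycle} to $w(S_p-1)$, for which
$\cN(w(S_p-1))\ll p\,m(w)/T+|w|_2$.  Theorem~\ref{thm:Frobenius} then proves
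\eqref{eq:B}.  For $w=1$, we bound the first term of \eqref{eq:cycle}
instead by
\[
 \tau_\Delta(S_p-1)\le\frac{p+2}{g}+\frac2p-1,
\]
which follows from \eqref{eq:Sp} and Lemma~\ref{lem:intersection}(ii).
This proves \eqref{eq:B1}.
\end{proof}

\subsection{Averaging over primes}

For $Q\le U\le T$, let $\Pi(U)$ be the set of primes in $[U,2U]$ not
dividing $N$.  It has $\gg U/\log U$ elements.  Put
\[
 R_U=\avg_{p\in\Pi(U)}S_p .
\]
Inequality \eqref{eq:A} and Lemma~\ref{lem:moments} give
\begin{equation}\label{eq:R}
 \mu(1)\ll1,\qquad \mu(R_U^2)\ll\frac{T^\eps}{U}+\frac{\xi U^2}{T}.
\end{equation}
Call a quantity \emph{negligible} if it is $O(T^\eps Q^{-1/2})$.  Write
$a\gtrsim b$ if $a-b$ is bounded below by a negligible quantity.

\begin{lemma}\label{lem:average}
Let $Q\le U\le T$.  Let $w$ be positive, with indices at most $T^5$, and
suppose
\[
 U\,m(w)\ll TQ^2,\qquad T|w|_\infty\ll U,\qquad \beta(w)\ll T^\eps .
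\]
If $\mu(wR_U)$ is negligible, then $\mu(w)\gtrsim0$.
\end{lemma}

\begin{proof}
For $p\in\Pi(U)$, let $w_p$ be the part of $w$ with indices divisible by
$p$.  Each index has at most $\ell=50/\eta$ prime factors in $\Pi(U)$.
Thus $\sum_pw_p\le\ell w$ coefficientwise.  Inequality \eqref{eq:B} gives
\[
 \mu(w-w_p)\gtrsim\mu(wS_p)-\mu(w_pS_p).
\]
By \eqref{eq:A}, we have $\mu(w_pS_p)\le6\beta(w_p)+O(\xi Q^2)$.  The
vectors $w_px$ are nonnegative, so
$\sum_p\beta(w_p)^2\le\ell^2\beta(w)^2$.  The average of $\beta(w_p)$ is
therefore negligible.  Averaging over $p$, we obtain
\[
 \mu\bigl(w-\avg w_p\bigr)\gtrsim\mu(wR_U)\gtrsim0 .
\]

Put $\theta=\ell/\#\Pi(U)$ and $w'=\theta w-\avg w_p$.  Then
$0\le w'\le\theta w$ coefficientwise, so \eqref{eq:A} gives
$-\mu(w')\gtrsim0$.  Since $(1-\theta)w=(w-\avg w_p)-w'$ and
$\theta\le1/2$, the lemma follows.
\end{proof}

\subsection{The dyadic blocks}

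Let $Y_0$ be the power of two in $[TQ,2TQ)$.  For $Y=1,2,4,\ldots,Y_0/2$,
put $D_Y=L_{2Y}-L_Y$.  Since $L_1=1$,
\begin{equation}\label{eq:dyadic}
 L_{Y_0}=1+\sum_YD_Y .
\end{equation}
Each $D_Y$ is a combination of the $T_n/n$ with $Y<n<4Y$, with
coefficients in $[0,1]$.  Hence $m(D_Y)\ll Y$.  A given $Z_{n,a}$ occurs in
$T_{nm^2}$ only if $m\equiv\pm a\pmod N$.  As $Y\le N^2Q$, this gives
$|D_Y|_\infty\ll Q^{1/2}/Y$.  Lemma~\ref{lem:moments} and \eqref{eq:A} give
\begin{equation}\label{eq:D}
 \beta(D_Y)\ll T^\eps,\qquad \mu(D_Y^tD_Y)\ll T^\eps+\frac{\xi Y^2}{T}.
\end{equation}

\begin{proposition}\label{prop:blocks}
We have $\mu(1)\gtrsim1$, and $\mu(D_Y)\gtrsim0$ for every $Y$.
\end{proposition}

\begin{proof}
For $Y\ge T^{1/2}$, put $U=TQ^2/Y$.  The element $D_Y$ satisfies the size
conditions of Lemma~\ref{lem:average}.  It therefore suffices to show that
$\mu(D_YR_U)$ is negligible.  Recall that $\xi=Q^{-10}$.

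\smallskip\noindent
\emph{The range $Y\ge T^{2/3}$.}
On the support of $\mu$, Proposition~\ref{prop:Kato} gives
$|D_Y(f)|^2\ll T^\eps U/Q^2$.  Also $U^3\le TQ^6$.  By Cauchy--Schwarz and
\eqref{eq:R},
\[
 |\mu(D_YR_U)|^2\ll T^\eps\frac U{Q^2}\Bigl(\frac1U+\frac{\xi U^2}T\Bigr)
 \ll T^\eps(Q^{-2}+\xi Q^4).
\]

\smallskip\noindent
\emph{The range $T^{1/2}\le Y<T^{2/3}$.}
By Cauchy--Schwarz, \eqref{eq:R}, and \eqref{eq:D},
\[
 |\mu(D_YR_U)|^2
 \ll T^\eps\Bigl(1+\frac{\xi Y^2}T\Bigr)\Bigl(\frac1U+\frac{\xi U^2}T\Bigr).
\]
We have $U^2\le TQ^4$, $Y^2\le TU$, and $YU=TQ^2$.  The right side is thus
$\ll T^\eps(Q^{-1}+\xi Q^4)$.

\smallskip\noindent
\emph{The range $Y<T^{1/2}$ and the identity.}
Let $D=D_Y$, or let $D=1$ and $Y=1$.  Choose one prime $p\nmid N$ between
$TQ/Y$ and $2TQ/Y$.  It exceeds every index of $D$.  Inequalities
\eqref{eq:B} and \eqref{eq:B1} give, respectively,
\[
 \mu(D_Y)\gtrsim\mu(D_YS_p),\qquad \mu(1)\gtrsim1+\mu(S_p).
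\]
It remains to prove $\mu(DS_p)\gtrsim0$.  The positive element $w=DS_p$
satisfies
\[
 m(w)\ll TQ,\qquad |w|_\infty\le|D|_\infty/p\ll1/T,\qquad
 \beta(w)\le3\beta(D).
\]
We may therefore use Lemma~\ref{lem:average} with $U=Q$.  Since
$|S_p(f)|\le3$,
\[
 |\mu(DS_pR_Q)|^2\le9\,\mu(D^tD)\,\mu(R_Q^2)\ll T^\eps/Q .
\]
This completes the last case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
The lower bound was proved in Proposition~\ref{prop:lower}.  If the upper
bound fails, then \eqref{eq:hypothesis} holds, since $H\ge h(j_E)$.  The sum
\eqref{eq:dyadic} has $O(\log T)$ terms.  Proposition~\ref{prop:blocks}
therefore gives $\mu(L_{Y_0})\gtrsim1$.  But Proposition~\ref{prop:Kato} and
$\mu(1)\ll1$ show that $\mu(L_{Y_0})$ is negligible.  This is impossible
for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\eta\le1/200$ with $1/(1-2\eta)\le1+\eps$.  If $T$ is bounded in
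terms of $\eta$, or if $d>T^{1-2\eta}$, there is nothing to prove.
Otherwise Theorem~\ref{thm:window} gives $T^{1-9\eta}\le d^4$; in
particular $d>1$.  It then gives
\[
 h(j_E)\le d^3T^{1+8\eta}\le d^{\,3+4(1+8\eta)/(1-9\eta)}<d^8,
\]
contrary to the hypothesis.
\end{proof}

\begin{remark}
For curves without complex multiplication one expects the exponent
$1/2$.  The exponent $1$ is a natural limit for arguments that use only
the vanishing of central values.  Let $N$ be prime, and pull back a point
of $X_0^+(N)$ to $X_1(N)$.  The resulting divisor has degree $N-1$.  Its
class is supported on newforms of root number $-1$, whatever its height.
It therefore satisfies \eqref{eq:intro-relation}.
\end{remark}

\end{document}
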